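# Measure rigidity for one-parameter unipotent flows on hyperbolic 3-manifolds of infinite volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the ergodic Radon measures of a one-parameter unipotent flow on $\Gamma\backslash\mathrm{PSL}_2(\mathbb C)$ when $\Gamma$ is a convex cocompact subgroup of an arithmetic lattice, has Fuchsian ends, and has critical exponent $\delta>3/2$. They are the closed orbits, the translates of Burger–Roblin measures of closed $\mathrm{PSL}_2(\mathbb R)$-orbits, and the Burger–Roblin measure of the whole space. This is an infinite-volume analogue of Ratner's theorem for a flow that is not horospherical. For a wider class of groups we classify the measures with sufficient recurrence and prove a Furstenberg-type slicing theorem for the limit set.

## 1. Introduction

Let $G=\mathrm{PSL}_2(\mathbb C)$ and $H=\mathrm{PSL}_2(\mathbb R)$. Write $n_z$ for the Möbius map $\zeta\mapsto\zeta+z$, and put $u_r=n_r$ and $v_\sigma=n_{i\sigma}$ for $r,\sigma\in\mathbb R$. These elements form the groups $N$, $U$ and $V$, and $N=UV$ is horospherical.

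Throughout, $\Gamma<G$ is torsion-free, Zariski dense, convex cocompact and not a lattice. Its limit set is $\Lambda$, its critical exponent is $\delta=\dim\Lambda<2$, and $X=\Gamma\backslash G$. We say that $\Gamma$ has *Fuchsian ends* if the convex core of $\Gamma\backslash\mathbb H^3$ has totally geodesic boundary.

### Previous results

Ratner [Ra] classified the finite invariant measures of unipotent flows. For infinite Radon measures the following is known.

- **Horospherical groups.** By Burger [Bu], Roblin [Ro] and Winter [Wi], the Burger–Roblin measure $m^{\rm BR}$ is, up to scaling, the only $N$-invariant Radon measure carried by $\{\Gamma g:g(\infty)\in\Lambda\}$. The analogue holds for non-elementary convex cocompact Fuchsian groups. Landesberg, Lee, Lindenstrauss and Oh [LLLO] extended this to directionally recurrent sets of Anosov groups. Choi and Kim [CK] completed the classification over the limit set of an Anosov group.
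- **The flow $U$.** Mohammadi and Oh [MO1] proved that $m^{\rm BR}$ is $U$-ergodic if and only if $\delta>1$; see also [MS]. For Fuchsian ends, orbit closures were classified by McMullen, Mohammadi and Oh [MMO1, MMO2], and in higher dimension by Lee and Oh [LO].
- **Products.** Mohammadi and Oh classified joinings of horospherical actions [MO2], and invariant measures on products with a compact factor [MO3]. In [MO2] they describe the general problem as one for which "even a conjectural picture is not clear".
- **The group $H$.** For Fuchsian ends, Miller [Mi] recently classified the $H$-invariant Radon measures on planes meeting the interior of the core. His theorem does not cover $U$-invariant measures: $m^{\rm BR}$ is not $H$-invariant.

To my knowledge, the $U$-invariant Radon measures on $X$ had not been classified for any $\Gamma$ as above.

### Results

We work under one of two hypotheses, each understood up to conjugation.

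**(I)** $\delta>1$, $\Gamma$ has algebraic matrix entries, and no circle has a non-elementary stabilizer in $\Gamma$.

**(II)** $\delta>3/2$, and one of the following holds: $\Gamma$ lies in an arithmetic lattice; or $\Gamma$ has algebraic entries and the circles with non-elementary stabilizer form a closed discrete set in the space of circles.

**Theorem A.** *Suppose that $\Gamma$ has Fuchsian ends and satisfies* (II). *Every $U$-invariant ergodic Radon measure on $X$ is a multiple of one of the following:*

1. *the length measure on a closed $U$-orbit;*
2. *the Burger–Roblin measure of a closed $H$-orbit, translated by an element of $V$;*
3. *$m^{\rm BR}$.*

Theorem A assumes no recurrence, entropy or additional invariance. For general ends we need a recurrence assumption. For a compact set $\Omega\subset X$ put
$$\mathsf R_x(m)=\#\{r\in\mathbb Z:|r|\le2^m,\ xu_r\in\Omega\}.$$
Logarithms are to base 2.

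**Theorem B.** *Let $\mu$ be a $U$-invariant ergodic Radon measure on $X$, and let $\Omega\subset X$ be compact.*

- *Under* (I), *if $\limsup\frac1m\log\mathsf R_x(m)>0$ almost everywhere, then $\mu$ is a multiple of $m^{\rm BR}$.*
- *Under* (II), *if $\liminf\frac1m\log\mathsf R_x(m)>\frac12$ almost everywhere, then $\mu$ is of type 2 or 3.*

**Theorem C.** *Under* (I) *or* (II), *every circle $C$ with elementary stabilizer satisfies $\dim_H(C\cap\Lambda)\le\delta-1$.*

Theorem C is a Kleinian analogue of the theorems of Shmerkin [Sh] and Wu [Wu] on Furstenberg's slicing conjecture. See [SU, ARW] for recent related work on slices and projections.

**Examples.** Take a closed arithmetic 3-manifold with an embedded non-separating totally geodesic surface [Mil]. Cut along the surface and glue $n$ copies in a row. The resulting group has Fuchsian ends. A cutoff function shows that the bottom of the spectrum is $O(1/n)$, so $\delta\to2$ by [Su2]. Thus Theorem A applies for all large $n$.

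More generally, a group with Fuchsian ends has algebraic entries, since it lies in the fundamental group of the doubled core. By Miller's arithmeticity theorem [Mi], it satisfies (II) whenever $\delta>3/2$ and every plane with non-elementary stabilizer is properly immersed. I do not know whether Theorem A holds without these two conditions.

### Method

Ratner's drift argument needs the orbit to spend a definite share of its returns at the scale where two nearby orbits separate. In infinite volume there is no a priori reason for this to happen.

We instead view the returns of a long orbit segment as the leaves of a tree, and study its entropy level by level. Projection inequalities, applied in both directions of time, force the dimension transverse to $H$ to be 0 or 3 wherever the tree branches. Dimension 0 means an excursion near a closed $H$-orbit. A complete excursion produces entropy at average rate at most $1/2$, whereas the generic rate is $\delta-1$. This is the source of the condition $\delta>3/2$. Dimension 3 leads to $V$-invariance.

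The use of projection theorems and an arithmetic closing lemma follows the finite-volume work of Lindenstrauss, Mohammadi and Wang [LM, LMW] and of Bénard and He [BH].

## 2. Preliminaries

Assume (I) or (II). Let $b_t(\zeta)=2^{-t}\zeta$. Implied constants may depend on $\Gamma$, on the test functions, and on the bounded sets in which variables range.

### The space of circles

Let $E$ be the real vector space of functions
$$w(z)=a_2|z|^2+2\operatorname{Re}(\bar a_1z)+a_0,\qquad a_0,a_2\in\mathbb R,\quad a_1\in\mathbb C.$$
The action $(gw)(z)=w(g^{-1}z)/|(g^{-1})'(z)|$ preserves the form $Q(w)=|a_1|^2-a_0a_2$. Write $\langle\cdot,\cdot\rangle$ for the associated pairing.

The stabilizer of $w_0=2\operatorname{Im}z$ is $H$, so $\mathcal Q=\{Q=1\}\cong G/H$ is the space of oriented circles. We identify $w_0^\perp$ with the real quadratic polynomials by restriction to $\mathbb R$. We use an $\mathrm{SU}(2)$-invariant norm on $E$. Then
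$$b_t^{-1}(a_2,a_1,a_0)=(2^{-t}a_2,\,a_1,\,2^ta_0),\qquad\|b_t\|=2^{|t|}.\tag{2.1}$$

### Standard facts

The following are standard consequences of convex cocompactness and Sullivan's shadow lemma [Su1].

**(P1)** There are $O(2^{\delta L})$ elements of $\Gamma$ of norm at most $2^L$. They have word length $O(L)$, and any commuting set of them has $O(L)$ elements.

**(P2)** Let $g$ and $z$ be bounded and $t\ge0$. Then $\Gamma gn_zb_t$ stays in a compact set if and only if $\operatorname{dist}(z,g^{-1}\Lambda)=O(2^{-t})$.

**(P3)** Let $\nu$ be the Patterson–Sullivan measure. Define $\nu_g=|g'|^{-\delta}g^{-1}_*\nu$ on $\mathbb C$, with the derivative taken from the Euclidean to the spherical metric. Then $\nu_g$ depends only on $\Gamma g$, and
$$\nu_{gn_zb_t}(B)=2^{\delta t}\nu_g(z+2^{-t}B).$$
For bounded $g$, bounded $z\in g^{-1}\Lambda$ and $\rho\le1$, we have $\nu_g(B(z,\rho))\asymp\rho^\delta$. In particular, a bounded part of a strip of width $\rho$ has mass $O(\rho^{\delta-1})$.

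### Special circles

**Lemma 2.1.** *After passing to a finite-index subgroup, there are an integer $D\ge1$ and an increasing family of $\Gamma$-invariant sets $\mathcal S(L)\subset\mathcal Q$, empty under* (I), *with the following properties for bounded $B\subset\mathcal Q$ and large $L$.*

(a) *Distinct points of $\mathcal S(L)\cap B$ are $\gtrsim2^{-L}$ apart.*

(b) *Suppose that $w\in B$, that $\gamma_1,\gamma_2\in\Gamma$ do not commute, that $\|\gamma_i\|\le2^{L/D}$, and that $|\gamma_iw-w|\le\rho\le2^{-2L}$. Then $\operatorname{dist}(w,\mathcal S(L))\le2^L\rho$.*

*Proof.* In all cases $\Gamma$ acts on $E$ by matrices over a number field. In (b), consider $M=(\gamma_1-1,\gamma_2-1):E\to E^2$. By (P1) and the product formula, every nonzero minor of $M$ has absolute value at least $2^{-O(L/D)}$. The same then holds for every nonzero singular value.

For large $D$, it follows that $w$ is within $2^L\rho$ of some $w^*\in\mathcal Q\cap\ker M$. The stabilizer of $w^*$ is non-elementary. If the points of $\mathcal Q$ with non-elementary stabilizer form a closed discrete set, possibly empty, take that set as $\mathcal S(L)$.

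Otherwise $\Gamma$ lies in an arithmetic lattice containing a non-elementary Fuchsian group. By [MR, §§9.5, 10.2], such a lattice is commensurable with $\mathrm{SO}(Q,\mathcal O_K)$ in a suitable basis of $E$. Here $K$ is totally real and the nontrivial conjugates of $Q$ are definite. Intersect $\Gamma$ with this group, and set
$$\mathcal S(L)=\Big\{\xi/\sqrt{Q(\xi)}:\ \xi\in\mathcal O_K^4,\ Q(\xi)>0,\ |\tau(Q(\xi))|\le2^L\text{ for all }\tau:K\to\mathbb R\Big\}.$$
If the normalized vector lies in $B$, all conjugates of $\xi$ have norm $O(2^{L/2})$. Taking field norms of the coordinates of $\xi\wedge\xi'$ gives separation $2^{-O(L)}$.

The kernel of $M$ is a line, because the stabilizer in $H$ of a nonzero vector of $w_0^\perp$ is abelian. It is spanned by a vector of $3\times3$ minors, all of whose conjugates are $O(2^{3L/D})$. Hence $w^*\in\mathcal S(L)$. Rescaling $L$ by a constant and enlarging $D$ gives (a) and (b). ∎

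Theorems A–C descend along finite covers: lift the measure and take one of its finitely many ergodic components. We therefore assume that Lemma 2.1 holds for $\Gamma$ itself.

For $w^*\in\mathcal S:=\bigcup_L\mathcal S(L)$, the set $Y(w^*)=\{\Gamma g:gw_0\in\Gamma w^*\}$ is a closed $H$-orbit. There are countably many of these orbits. A geodesic ray in the corresponding plane that ends in $\Lambda$ stays in a compact part of $Y(w^*)$. So the circle meets $\Lambda$ exactly in the conical limit set of its stabilizer. This stabilizer is therefore convex cocompact, possibly elementary.

Define a function on $X$ by
$$d_L(g)=\min\Big(1,\ \inf_{w^*\in\mathcal S(L)}|g^{-1}w^*-w_0|\Big).$$
It is nonincreasing in $L$, and $d_L(gh)\le\|h\|\,d_L(g)$ for $h\in H$.

## 3. Entropy and projections

### Systems

We consider sequences of random variables $\xi$ taking $2^{O(L)}$ values, where $L\to\infty$. The sequence index is suppressed, and "w.h.p." means with probability tending to 1.

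We say that $\xi$ has *exponent* $\operatorname{ex}(\xi)$ if $-L^{-1}\log P(\xi=\xi(\omega))$ converges in probability to the constant $\operatorname{ex}(\xi)$. The Shannon entropy then satisfies $\operatorname{Ent}(\xi)/L\to\operatorname{ex}(\xi)$, so exponents obey the usual entropy inequalities. Also, any set of $2^{(\operatorname{ex}(\xi)-\varepsilon)L}$ values has probability $o(1)$.

Write $\operatorname{ex}(\xi\mid\xi')=\operatorname{ex}(\xi,\xi')-\operatorname{ex}(\xi')$. One variable *determines* another if it leaves only boundedly many possibilities for it.

Pull a Dirichlet fundamental domain back from $\mathbb H^3$ to $G$, and write $g=\gamma(g)[g]$ with $\gamma(g)\in\Gamma$ and $[g]$ in this domain.

Let $g$ be a sequence of finitely supported random elements of $G$, and let $I$ be an interval. Suppose that for each $t\in I$, the point $\Gamma gb_{tL}$ eventually lies in a fixed compact set. Put
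$$w(t)=[gb_{tL}]w_0,\qquad\gamma_{a,b}=\gamma(gb_{aL})^{-1}\gamma(gb_{bL}).$$
Let $W_{t,k}$ be the dyadic cube in $E$ of side $2^{-\lfloor kL\rfloor}$ containing $w(t)$. We call the sequence a *system* if every finite tuple of the variables $\gamma_{a,b}$ and $W_{t,k}$ has an exponent.

We have
$$w(b)=\gamma_{a,b}^{-1}w(a),\qquad\|\gamma_{a,b}\|\asymp2^{(b-a)L}.$$
Together with (P1), this shows that exponents are Lipschitz in all parameters, and that it suffices to check their existence at rational parameters. By the geometry of shadows:

> **(S)** $\gamma_{a,b}$ and the point $[gb_{aL}](0)$, known to precision $2^{-(b-a)L}$, determine each other.

Put $T(t,k)=\operatorname{ex}(W_{t,k})$. This is nondecreasing and 3-Lipschitz in $k$, with $T(t,0)=0$. The system has *forward rate* $\alpha$ if
$$\operatorname{ex}(\gamma_{a,b}\mid W_{a,k})=\alpha(b-a)\qquad\text{whenever }k\ge b-a.$$
It has *backward rate* $\alpha^*$ if the same holds with $W_{b,k}$ and $\alpha^*$. Right multiplication by $\zeta\mapsto-1/\zeta$, an element of $H$, reverses time and exchanges the two notions.

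For a fixed step $[t,t+s]$ write $\gamma=\gamma_{t,t+s}$ and
$$p(k)=\operatorname{ex}(W_{t+s,k}\mid W_{t,k},\gamma),\qquad q(k)=\operatorname{ex}(W_{t,k}\mid W_{t+s,k},\gamma).$$
The chain rule gives
$$T(t,k)+\operatorname{ex}(\gamma\mid W_{t,k})+p(k)=T(t+s,k)+\operatorname{ex}(\gamma\mid W_{t+s,k})+q(k).\tag{3.1}$$

### Projection inequalities

Write $|\mathcal A|_\rho$ for the $\rho$-covering number of a set $\mathcal A$. We use Bourgain's projection theorem [Bo] in the form of He [He, Theorem 1].

**Projection theorem.** *For $0<c<3$ and $\kappa>0$ there is $\varepsilon_0>0$ such that the following holds for small $\rho$. Let $\mathcal A$ lie in the unit ball of $\mathbb R^3$, with $|\mathcal A|_\rho\ge\rho^{-c+\varepsilon_0}$, and let $\lambda$ be a probability measure on $\mathbb P^2$. Suppose that for all $r\ge\rho$, all $x$ and all projective lines $\ell$,*
$$|\mathcal A\cap B(x,r)|_\rho\le\rho^{-\varepsilon_0}r^\kappa|\mathcal A|_\rho,\qquad\lambda\{\theta:\operatorname{dist}(\theta,\ell)\le r\}\le\rho^{-\varepsilon_0}r^\kappa.$$
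*Then for $\theta$ outside a set of $\lambda$-measure $\rho^{\varepsilon_0}$, every $\mathcal A'\subset\mathcal A$ with $|\mathcal A'|_\rho\ge\rho^{\varepsilon_0}|\mathcal A|_\rho$ has orthogonal projection to $\theta$ of covering number at least $\rho^{-c/3-\varepsilon_0}$.*

**Lemma 3.1.** *Suppose that a system has forward rate $\alpha>0$, and let $k\ge s$.*

(a) $p(k)\ge\frac13\big(T(t,k+s)-T(t,k)\big)\ge q(k+s)$.

(b) *For $0<c<3$ there is $\varepsilon=\varepsilon(c,\alpha)>0$ with the following property. If $s=1$ and $|T(t,k+\tau)-T(t,k)-c\tau|\le\varepsilon$ for $0\le\tau\le1$, then $p(k)\ge c/3+\varepsilon$.*

*Proof.* Write $W=W_{t,k}$, $W'=W_{t,k+s}$ and $\rho=2^{-sL}$. For each value of $W$, choose a bounded $g_W$ with $g_Ww_0\in W$.

The $w_0$-component of $g_W^{-1}w(t)$ is $1+O(2^{-2kL})$. Let $z\in w_0^\perp$ be its other component, multiplied by $2^{kL}$. Given $W$, knowing $W'$ is equivalent to knowing $z$ to precision $\rho$. We round $z$ so that it is a function of $W'$.

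Let $e\in w_0^\perp$ be the null vector $(1,0,0)$, so that $a_0=-2\langle w,e\rangle$. The null vector $g_W^{-1}[gb_{tL}]e$ has $w_0$-component $O(2^{-kL})$. By (S), its direction is within $O(\rho)$ of a unit null vector $\theta\in w_0^\perp$ depending only on $(W,\gamma)$.

Now $\gamma^{-1}$ is $b_{sL}^{-1}[gb_{tL}]^{-1}$ followed by a bounded element of $G$. By (2.1), with all quantities taken to precision $\rho$:

- given $(W,\gamma)$, the variables $W_{t+s,k}$ and $\langle z,\theta\rangle$ determine each other;
- $(W_{t+s,k+s},\gamma)$ determines $W$ and $z\bmod\mathbb R\theta$.

(a) Take three copies $\gamma^1,\gamma^2,\gamma^3$ of $\gamma$, conditionally independent given $W'$, and let $\gamma^\bullet$ be the triple. Their conditional mutual information with $W'$ satisfies
$$I(\gamma^\bullet;W'\mid W)\le3\big(\operatorname{Ent}(\gamma\mid W)-\operatorname{Ent}(\gamma\mid W')\big)=o(L).\tag{3.2}$$

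Fix a small $\tau>0$. Since $\operatorname{ex}(\gamma_{t,t+\tau}\mid W')=\alpha\tau>0$, property (S) shows that the three directions $\theta_i$ are w.h.p. $2^{-\tau L}$-separated. They lie on a nondegenerate conic, so their determinant is $\gtrsim2^{-3\tau L}$.

Given $(W,\gamma^\bullet)$, the three numbers $\langle z,\theta_i\rangle$ therefore leave $2^{O(\tau L)}$ possibilities for $W'$. With (3.2), this gives $\operatorname{ex}(W'\mid W)\le3p(k)+O(\tau)$.

For the other inequality, write $z=\sum z_i\theta_i$ and discretize the $z_i$ at scale $\rho$. Up to $2^{O(\tau L)}$ possibilities, $z\bmod\mathbb R\theta_i$ is equivalent to $(z_l)_{l\ne i}$. By the second item above and (3.2),
$$q(k+s)L\le\operatorname{Ent}\big(z_i\mid W,\gamma^\bullet,(z_l)_{l\ne i}\big)+O(\tau L).$$
By the chain rule, the sum of these three entropies is at most $\operatorname{Ent}(W'\mid W)+O(\tau L)$. Let $\tau\to0$.

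(b) Take $\varepsilon_0$ for $\kappa=\min(c,\alpha/2)$, and let $\varepsilon$ be much smaller. Consider the variables $W$, $W'$, $\gamma$, $W_{t+1,k}$, together with $W_{t,k+\tau}$ and $\gamma_{t,t+\tau}$ for $\tau\in\varepsilon\mathbb Z\cap[0,1]$. Let $\mathcal G$ be the event that the normalized information of every tuple of these is within $\varepsilon$ of its exponent.

Fix a value of $W$ with $P(\mathcal G\mid W)\ge1/2$. Let $\mathcal A$ be the set of values of $z$ on $\mathcal G$ over this value. Let $\lambda$ be the law of $\theta$ given $W$ and $\mathcal G$.

Then $|\mathcal A|_\rho=\rho^{-c+O(\varepsilon)}$, and the part of $\mathcal A$ in any $r$-ball has covering number at most $\rho^{-O(\varepsilon)}r^c|\mathcal A|_\rho$. By (S), an arc of length $r$ has $\lambda$-mass at most $\rho^{-O(\varepsilon)}r^\alpha$. The $r$-neighborhood of a line meets the conic in at most two arcs of length $O(\sqrt r)$. So the projection theorem applies. The Lorentz pairing differs from the Euclidean one only by a fixed linear map.

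The values of $\gamma$ with $P(\mathcal G\mid W,\gamma)\ge1/4$ carry at least half of $\lambda$. For each of them, the values of $z$ occurring with $\gamma$ on $\mathcal G$ form a set of covering number at least $\rho^{-c+O(\varepsilon)}$. Its image under $\langle\cdot,\theta\rangle$ has covering number at most $\rho^{-p(k)-O(\varepsilon)}$. Hence $p(k)\ge c/3+\varepsilon_0-O(\varepsilon)$. ∎

**Lemma 3.2.** *Suppose that a system on $\mathbb R$ has forward rate $\alpha>0$ and backward rate $\alpha^*$, and that $\inf_{k>0}T(0,k)/k>0$. Then $T(0,k)=3k$ for all $k$, and $\alpha,\alpha^*\le\delta-1$.*

*Proof.* Sum (3.1) with $s=1$ over $k=1,\dots,n$, and use $p(k)\ge q(k+1)$. This gives
$$\sum_{k\le n}T(t+1,k)-\sum_{k\le n}T(t,k)\ge n(\alpha-\alpha^*)-3.$$
For fixed $n$, the sums on the left are bounded in $t$. Hence $\alpha^*\ge\alpha>0$.

Lemma 3.1(a) therefore also applies with time reversed, and gives $q(k)\ge p(k+s)$. Put $\Delta(k)=T(0,k+s)-T(0,k)$. For the step $[0,s]$ and $k\ge s$, we obtain
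$$\Delta(k)/3\ \ge\ q(k+s)\ \ge\ p(k+2s)\ \ge\ \Delta(k+2s)/3.\tag{3.3}$$
Let $k<k'$ be points of differentiability of $T(0,\cdot)$. Iterating (3.3) with $s=(k'-k)/2n$ and letting $n\to\infty$ shows that the derivative at $k$ is at least the derivative at $k'$. So $T(0,\cdot)$ is concave. Let $c\in(0,3]$ be its limiting slope.

Suppose $c<3$, and take $s=1$. Then (3.3) gives $p(k)\to c/3$, whereas Lemma 3.1(b) gives $p(k)\ge c/3+\varepsilon$ for large $k$. So $c=3$, and concavity gives $T(0,k)=3k$.

Finally, given $\gamma_{0,1}$, the circle $w(0)$ passes within $O(2^{-L})$ of a known point. This leaves $O(2^{2L})$ values for $W_{0,1}$. By (P1),
$$3+\alpha=\operatorname{ex}(W_{0,1},\gamma_{0,1})\le\delta+2.$$
The same argument bounds $\alpha^*$. ∎

## 4. The tree of returns

For a compact set $\Omega\subset X$, the set of *leaves* is
$$\mathcal L(g,m)=\{r\in2^{-m}\mathbb Z\cap[-1,1]:\Gamma gu_rb_m\in\Omega\}.$$
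A *tree* is a system on $[0,1]$ of the form $g_ju_r$ with $L=m_j$, where $g_j$ is bounded and $r$ is uniform on a set $R_j\subset\mathcal L(g_j,m_j)$. Compactness at intermediate times follows from (P2).

We also require that, for rational $\eta>0$, the limits in probability
$$\varphi_\eta(t)=\lim-\tfrac1m\log d_{\eta m}(gu_rb_{tm})\in[0,\infty]$$
exist and are constants. These functions are 1-Lipschitz in $t$, and they decrease to a function $\varphi$ as $\eta\downarrow0$.

**Lemma 4.1.** *Any nonempty sets $R_j\subset\mathcal L(g_j,m_j)$, with $g_j$ bounded and $m_j\to\infty$, contain along a subsequence subsets of relative size $2^{-o(m_j)}$ that form a tree.*

*Proof.* Enumerate the tuples with rational parameters and the quantities defining $\varphi_\eta(t)$ for rational $t$. Let $n_j\to\infty$ slowly. Partition $R_j$ according to the integer parts of the information functions of the first $n_j$ tuples. Refine by the first $n_j$ of the other quantities, taken to precision $1/n_j$ in a metric on $[0,\infty]$. There are $2^{o(m_j)}$ classes. Keep the largest.

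Suppose that a tuple has information in $[l,l+1)$ on this class. It takes at most $2^{l+1}$ values there, each with conditional probability at most $2^{-l+o(m_j)}$. So its new information is $l+o(m_j)$ w.h.p. A diagonal subsequence finishes the proof. ∎

We only use trees with $\varphi(0)<\infty$, and only those $\eta$ for which $\varphi_\eta$ is finite. Under (I), $\varphi_\eta\equiv0$.

In a tree, $\gamma_{0,t}$ and $r$ known to precision $2^{-tm}$ determine each other. Thus
$$A(t):=\operatorname{ex}(\gamma_{0,t})$$
is nondecreasing and 1-Lipschitz, with $A(0)=0$ and $A(1)=\lim m_j^{-1}\log|R_j|$. Since $\gamma_{0,a}$ determines $w(a)$,
$$\operatorname{ex}(\gamma_{a,b}\mid W_{a,k})\ge A(b)-A(a).\tag{4.1}$$

### Excursions

**Lemma 4.2.** *Let $J$ be a compact interval on which $\varphi_\eta>\eta$. On $J$,*
$$\varphi_\eta(t)=\min(c_1+t,\ c_2,\ c_3-t)$$
*for some $c_i\in(-\infty,\infty]$, and $A$ is constant on any subinterval where $\varphi_\eta$ is nondecreasing. Consequently, almost everywhere on $\{\varphi>0\}$, either $A'=0$ or $\varphi'=-1$.*

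*Proof.* By Lemma 2.1(a), w.h.p. at each time in $J$ the distance $d_{\eta m}$ is attained by a unique $w^*\in\mathcal S(\eta m)$. The same separation shows that $w^*$ does not change along $J$, and that it is determined by $\gamma_{0,a}$ for any $a\in J$.

Let $P$ be the polynomial component of $g^{-1}w^*$. By (2.1),
$$d_{\eta m}(gu_rb_{tm})\asymp\max\big(2^{-tm}|P''|,\ |P'(r)|,\ 2^{tm}|P(r)|\big).$$
This gives the stated form of $\varphi_\eta$.

Suppose that $\varphi_\eta$ is nondecreasing on $[a,b]\subset J$, and let $a<t<b$. The third term grows exponentially in time, so w.h.p. it is not the maximum at time $t$. Hence $r$ is within $O(2^{-tm})$ of a complex root of $P$. Thus, w.h.p., $\gamma_{0,a}$ determines $\gamma_{0,t}$, and $A(t)=A(a)$.

On a compact subinterval of $\{\varphi>0\}$, uniqueness of $w^*$ gives $\varphi_\eta=\varphi$ for small $\eta$. The last assertion follows. ∎

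### Regular times

**Lemma 4.3.** *Suppose that $0\le\Phi(a,b)\le C(b-a)$ and $\Phi(a,c)\le\Phi(a,b)+\Phi(b,c)$ for $a<b<c$. There is a bounded function $\Phi'$ with $\Phi(a,b)\le\int_a^b\Phi'$ such that, for almost every $t$ and all $a<b$,*
$$\varepsilon^{-1}\Phi(t+\varepsilon a,t+\varepsilon b)\to(b-a)\Phi'(t)\qquad(\varepsilon\downarrow0).$$

*Proof.* The supremum of the sums of $\Phi$ over partitions of $[a,b]$ is additive and Lipschitz, so it has the form $\int_a^b\Phi'$. The defect $\int_a^b\Phi'-\Phi(a,b)$ is nonnegative and superadditive. Its sum over a suitable partition of $[0,1]$ is arbitrarily small.

By the Vitali covering theorem, the defect of $[t-\varepsilon,t+\varepsilon]$ is therefore $o(\varepsilon)$ for almost every $t$. The defect is monotone under inclusion, so Lebesgue differentiation finishes the proof. ∎

Apply this to
$$\Phi_n(a,b)=\operatorname{ex}(\gamma_{a,b}\mid W_{a,n(b-a)}),\qquad n\in\mathbb N.$$
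These functions are subadditive because $(W_{a,k},\gamma_{a,b})$ determines $W_{b,k-(b-a)}$.

Clearly $\Phi_n\le\Phi_1$. Conversely, split $[a,b]$ into $l$ equal parts. On all but the last $n$ parts, the remaining precision is at least $n$ times the length of a part. Hence
$$\Phi_1(a,b)\le\int_a^b\Phi_n'+O(n/l).$$
So all the $\Phi_n'$ agree almost everywhere with one function $\alpha(t)$. Define $\alpha^*(t)$ in the same way with time reversed.

Call $t\in(0,1)$ *regular* if $\varphi(t)=\varphi'(t)=0$, $A'(t)>0$, and $t$ avoids the exceptional null sets above. Almost every point of $\{\varphi=0,\ A'>0\}$ is regular.

**Proposition 4.4.** *At a regular time $t$:*

(a) *$\varphi_\eta(t)\le2\eta$ for all small $\eta$;*

(b) *$T(t,k)/k\to3$ as $k\to0$;*

(c) *$A'(t)\le\alpha(t)\le\delta-1$ and $\alpha^*(t)\le\delta-1$.*

*Proof.* (a) Choose $s_0<t/4$ so small that $\varphi(t-s_0)<s_0$ and the following holds: for $0<R\le2s_0$, the function $A$ is nonconstant on every interval of length $R/2$ in $[t-2R,t]$. This is possible because $\varphi'(t)=0$ and $A'(t)>0$. For small $\eta$, both $\varphi_\eta(t)$ and $\varphi_\eta(t-s_0)$ are less than $s_0$.

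Suppose $\varphi_\eta(t)>2\eta$. Let $[t_1,t]$ be the maximal interval ending at $t$, possibly a point, on which $\varphi_\eta$ has slope $-1$. Then $t_1>t-s_0$, so $R:=\varphi_\eta(t_1)$ satisfies $t-t_1\le R\le2s_0$.

On $[t_1-R/2,t_1]$ we have $\varphi_\eta>\eta$. By Lemma 4.2, $\varphi_\eta$ is nondecreasing there and $A$ is constant. This contradicts the choice of $s_0$.

(b), (c) Take a small rational $s$, and put $\eta=3Ds$ and $k=4\eta$. We claim that
$$T(t,k)\ge A(t)-A(t-s).\tag{4.2}$$
Otherwise $\operatorname{ex}(\gamma_{0,t}\mid\gamma_{0,t-s},W_{t,k})>0$. So w.h.p. a leaf $r$ shares its value of $(\gamma_{0,t-s},W_{t,k})$ with leaves $r'$ that give exponentially many distinct elements
$$\gamma(gu_{r'}b_{tm})^{-1}\gamma(gu_rb_{tm}).$$
These elements have norm $O(2^{2sm})$, and they move $w(t)$ by $O(2^{-km})$. By (P1), two of them do not commute. Lemma 2.1(b) with $L=\eta m$ gives $\varphi_\eta(t)\ge3\eta$, contrary to (a). This proves (4.2).

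We now magnify at $t$. Let $\varepsilon_i\downarrow0$. Since exponents are Lipschitz, we may pass to a subsequence along which all exponents at times $t+\varepsilon_ia$ and precisions $\varepsilon_ik$, divided by $\varepsilon_i$, converge.

Choose $j_i$ so large that $\varepsilon_im_{j_i}\to\infty$ and the following holds. With probability at least $1-1/i$, the normalized information of each of the first $i$ rational rescaled tuples is within $\varepsilon_i/i$ of its exponent. The random frames $g_{j_i}u_rb_{tm_{j_i}}$, with $L=\varepsilon_im_{j_i}$, then form a system on $\mathbb R$.

By Lemma 4.3, this system has forward rate $\alpha(t)$ and backward rate $\alpha^*(t)$. By (4.1), $\alpha(t)\ge A'(t)>0$. By (4.2), its function $T(0,k)$ is at least $A'(t)k/(12D)$. Lemma 3.2 now gives (c). It also gives (b), since the sequence $\varepsilon_i$ was arbitrary. ∎

**Proposition 4.5.** *Every tree has the following properties.*

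(a) $A(1)\le\delta-1+\varphi(0)/2$.

(b) *A regular time exists if $A(1)>0$ under* (I), *or if $A(1)>(1+\varphi(0))/2$ under* (II).

(c) *If $\varphi(0)=0$ and $A(1)=\delta-1$, then $T(1-k,k)/k\to3$ as $k\to0$.*

*Proof.* By Lemma 4.2, $A'\le(1-\varphi')/2$ almost everywhere on $\{\varphi>0\}$. Therefore
$$A(1)\le\int_{\{\varphi=0\}}A'+\tfrac12|\{\varphi>0\}|+\tfrac12\varphi(0).$$
On $\{\varphi=0\}$, Proposition 4.4 gives $A'\le\delta-1$ almost everywhere. Under (I) we have $\varphi\equiv0$, and under (II) we have $\delta-1>1/2$. This proves (a) and (b).

In (c), equality forces $\varphi\equiv0$ and $A'=\delta-1$ almost everywhere. By (4.1), Lemma 4.3 and Proposition 4.4(c), the tree itself has forward rate $\delta-1$, and
$$\operatorname{ex}(\gamma_{a,b}\mid W_{b,k})\le(\delta-1)(b-a)\qquad(k\ge b-a).$$
Now (3.1) and Lemma 3.1(a) give, for $k\ge2s$,
$$T(t+s,k)\ge\tfrac13\big(T(t,k-s)+T(t,k)+T(t,k+s)\big).$$
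Given $t<t'$, iterate this $n$ times with $s=(t'-t)/n$. The second argument performs a mean-zero random walk of total variance $O(1/n)$. By Kolmogorov's inequality, the walk stays within $o(1)$ of $k$ with probability tending to 1. Hence $T(t',k)\ge T(t,k)$.

Fixing a regular time $t$, we get $T(1-k,k)\ge T(t,k)=(3-o(1))k$. ∎

## 5. Cancellation in the $V$-direction

Let $\mathcal F$ be the linear span of the functions $x\mapsto F(x)-F(xv_\sigma)$, where $F$ is Lipschitz and compactly supported on $X$. With $\psi(r)=\max(0,1-|r|)$ and integers $s\ge0$, put
$$\Sigma_sf(g)=\int\psi(2^{-s}r)f(gb_su_r)\,dr,$$
$$S_sf(g)=2^{(1-\delta)s}\Sigma_sf(g)=2^{(2-\delta)s}\int\psi(r)f(gu_rb_s)\,dr.$$

### Most circles

We use the following packing argument twice. The box
$$\mathsf B(g,\rho)=\{gh\exp\xi:\ h\in H,\ \operatorname{dist}(h,1)\le\rho,\ \xi\in\operatorname{Lie}G,\ |\xi|\le\rho2^{-s}\}$$
has Haar measure $\gtrsim\rho^62^{-3s}$. Boxes whose centers have $2^{-s}$-separated images in $\mathcal Q$ have bounded overlap. Suppose that $\mathcal E$ is bounded, $\Psi\ge0$, and $\Psi\ge\lambda$ on $\mathsf B(g,\rho)$ for every $g\in\mathcal E$. Then, for a bounded set $B'$ containing these boxes,
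$$|\mathcal Ew_0|_{2^{-s}}\lesssim2^{3s}\rho^{-6}\lambda^{-1}\int_{B'}\Psi.\tag{5.1}$$

**Lemma 5.1.** *For $f\in\mathcal F$ and bounded $B\subset G$ there is $c>0$ such that*
$$\big|\{gw_0:g\in B,\ |S_sf(g)|>2^{-cs}\}\big|_{2^{-s}}\lesssim2^{(3-c)s}.$$

*Proof.* We first show that, for bounded $B'$ and some $c_1>0$,
$$\int_{B'}|S_sf|\lesssim2^{-c_1s}.\tag{5.2}$$
The argument follows Kaufman's Fourier proof of Marstrand's theorem. We may assume $f=F-F(\cdot\,v_{\sigma_0})$. Let $\mathsf k_\theta(\zeta)=e^{i\theta}\zeta$. For bounded $g$ put
$$G_\theta(z)=2^{(2-\delta)s}\,\psi(\operatorname{Re}e^{-i\theta}z)\,F(gn_zb_s\mathsf k_\theta)\,1_{|z|\le4}.$$
Write $\mathcal R_\theta\phi(\sigma)=\int\phi(e^{i\theta}(r+i\sigma))\,dr$ and $a=2^{-s}\sigma_0$. For $|\sigma|\le1$ and large $s$,
$$S_sf(g\mathsf k_\theta v_\sigma)=\mathcal R_\theta G_\theta(\sigma)-\mathcal R_\theta G_\theta(\sigma+a).$$

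By (P2) and (P3), the integral of $|G_\theta|$ over any $\rho$-ball is $O(\rho^\delta)$, and $\|G_\theta-G_{\theta'}\|_1\lesssim|\theta-\theta'|$. Fix $\kappa>0$ with $1+2\kappa<\delta$. For $\phi=G_{\theta_0}$, the Fourier slice theorem and the Fourier formula for the Riesz energy give
$$\iint|\mathcal R_\theta\phi(\sigma)-\mathcal R_\theta\phi(\sigma+a)|^2\,d\sigma\,d\theta\lesssim|a|^{2\kappa}\int|\hat\phi(\xi)|^2|\xi|^{2\kappa-1}d\xi\lesssim2^{-2\kappa s}.$$
Divide the circle into arcs of length $\rho$, and freeze $G_\theta$ on each arc. Then
$$\int_0^{2\pi}\!\!\int_{-1}^1|S_sf(g\mathsf k_\theta v_\sigma)|\,d\sigma\,d\theta\lesssim\rho+\rho^{-1}2^{-\kappa s}.$$
Taking $\rho=2^{-\kappa s/2}$ and integrating over $g$ proves (5.2).

Next, for a large constant $C$, put
$$M_s(g)=2^{(2-\delta)s}\,\big|\{r\in[-2,2]:\operatorname{dist}(r,g^{-1}\Lambda)\le C2^{-s}\}\big|.$$
If $h\in H$ is $\rho$-close to $1$ and $r$ is bounded, then $u_{-h(r)}hu_r$ fixes $0$ and is $O(\rho)$-close to $1$. The map $h'\mapsto b_s^{-1}h'b_s$ does not expand the stabilizer of $0$. Hence, for $gh\exp\xi\in\mathsf B(g,\rho)$,
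$$h\exp(\xi)\,u_rb_s=u_{h(r)}b_s\exp O(\rho).$$
Changing variables gives, for small $\rho$,
$$|S_sf(g')-S_sf(g)|\lesssim\rho M_s(g)\qquad(g'\in\mathsf B(g,\rho)).\tag{5.3}$$

Let $c=c_1/14$. Define $M_s'$ like $M_s$, but with the interval $[-3,3]$ and a larger constant. Then $M_s'\gtrsim M_s(g)$ on $\mathsf B(g,\rho_0)$ for a small constant $\rho_0$. Integration along $V$ and (P3) give $\int_{B'}M_s'\lesssim1$. By (5.1), the frames with $M_s(g)>2^{cs}$ contribute $O(2^{(3-c)s})$.

If $M_s(g)\le2^{cs}$ and $|S_sf(g)|>2^{-cs}$, then (5.3) gives $|S_sf|>2^{-cs}/2$ on a box with $\rho\asymp2^{-2cs}$. By (5.1) and (5.2), these frames contribute $O(2^{(3+13c-c_1)s})$. ∎

### Every Diophantine circle

The identity $\psi(r)=\frac12\psi(2r+1)+\psi(2r)+\frac12\psi(2r-1)$ gives
$$\Sigma_{s+1}f(g)=\tfrac12\Sigma_sf(gu_{-1/2}b_1)+\Sigma_sf(gb_1)+\tfrac12\Sigma_sf(gu_{1/2}b_1).$$
Iteration expands $\Sigma_mf(g)$ along paths of *nodes* $(i,r)$, where $0\le i\le m$ and $r\in2^{-i}\mathbb Z\cap(-1,1)$. The frame of a node is $y=gu_rb_i$. The paths reaching it have total weight $\psi(r)\le1$.

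Suppose that some nodes are declared good. Call a leaf *bad* if, at every level $i$, some node within $2^{-i}$ of it is not good. Stop each path at its first good node. If $\Omega\supset(\operatorname{supp}f)u_{[-1,1]}$, we obtain
$$|\Sigma_mf(g)|\le\sum_{\text{good nodes}}|\Sigma_{m-i}f(y)|+O(\#\{\text{bad leaves}\}).\tag{5.4}$$

Call $g$ *$(m,\varepsilon,\eta)$-Diophantine* if $d_L(g)\ge2^{-3L}$ for all integers $L\in[\varepsilon m,\eta m]$.

**Proposition 5.2.** *Given $f\in\mathcal F$, a bounded set $B\subset G$ and $\eta>0$, there is $\varepsilon>0$ such that, for all large $m$, every $(m,\varepsilon,\eta)$-Diophantine $g\in B$ satisfies $|S_mf(g)|\le2^{-\varepsilon m}$.*

*Proof.* Suppose that there are counterexamples $(g_j,m_j,\varepsilon_j)$ with $\varepsilon_j\to0$ and $m_j\to\infty$. Any tree based at $g_j$ whose depth is comparable to $m_j$ has $\varphi(0)=0$.

By (P2), the nodes of level $i$ with $\Sigma_{m-i}f(y)\ne0$ belong to $\mathcal L(g,i)$ for a suitable compact set. By Lemma 4.1 and Proposition 4.5(a), their number is at most $2^{(\delta-1)i+\tau_jm}$, uniformly in $i\le m$, where $\tau_j\to0$. For $i=o(m)$ this bound is trivial. We may take $\tau_j\ge\max(\varepsilon_j,m_j^{-1/2})$.

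Take $c$ from Lemma 5.1 for a sufficiently large bounded set. Declare a node good if $s=m-i\ge\sqrt{\tau_j}\,m$ and $|S_sf(y)|\le2^{-cs}$. The good nodes contribute to (5.4) at most
$$(m+1)\,2^{(\delta-1+\tau_j-c\sqrt{\tau_j})m}=o\big(2^{(\delta-1-\varepsilon_j)m}\big).$$
So there are at least $2^{(\delta-1-o(1))m}$ bad leaves. By Lemma 4.1, they contain a tree with $\varphi(0)=0$ and $A(1)=\delta-1$.

Fix $k\in(0,1)$. For a bad leaf, $w(1-k)$ lies in the exceptional set of Lemma 5.1 with $s=\lfloor km\rfloor$. Thus $T(1-k,k)\le(3-c)k$ for every $k$. This contradicts Proposition 4.5(c). ∎

## 6. A lower bound for the number of returns

To use Proposition 5.2, we must show that the number of returns exceeds the error term. Put $\psi_s(r)=2^s\psi(2^sr)$ and
$$\Theta_s(g)=\int\psi(\operatorname{Re}z)\,\psi_s(\operatorname{Im}z)\,d\nu_g(z).$$
The function $\Theta_1$ is locally Lipschitz on $X$, and
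$$\Theta_1-\Theta_0=\tfrac14\big(2\Theta_1-\Theta_1(\cdot\,v_{1/2})-\Theta_1(\cdot\,v_{-1/2})\big).$$
By (P3),
$$S_s(\Theta_1-\Theta_0)(g)=\int(\psi*\psi_s)(\operatorname{Re}z)\,(\psi_{s+1}-\psi_s)(\operatorname{Im}z)\,d\nu_g.$$
For bounded $g$, (P2) lets us cut $\Theta_1$ off outside a compact set without changing this expression. Also $\psi*\psi_s=\psi+O(2^{-s})$. So for some $f_0\in\mathcal F$, the strip bound in (P3) gives
$$\Theta_{s+1}(g)-\Theta_s(g)=S_sf_0(g)+O(2^{-(\delta-1)s}).\tag{6.1}$$

Let $\mathbb E_n$ denote averaging over dyadic intervals of length $2^{-n}$.

**Lemma 6.1.** *For $g$ in a bounded set, the image of $\psi(\operatorname{Re}z)\,d\nu_g$ under $\operatorname{Im}$ has a density $\varrho_g$ on $[0,1]$, and $\|\varrho_g-\mathbb E_n\varrho_g\|_1\lesssim2^{-cn}$ for some $c>0$.*

*Proof.* The function $\sigma\mapsto\Theta_s(gv_\sigma)$ is the convolution of this image measure with $\psi_s$. Take $\varepsilon$ from Proposition 5.2 for $f_0$ and $\eta=1/3$. Where $gv_\sigma$ is $(s,\varepsilon,1/3)$-Diophantine, (6.1) shows that $\Theta_{s+1}-\Theta_s$ is exponentially small. Under (I), this covers every $\sigma\in[-1,2]$.

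Under (II), the curve $\sigma\mapsto gv_\sigma w_0$ is a line segment traversed at speed $\asymp1$. By Lemma 2.1(a), the Diophantine condition at height $L$ fails only on $O(2^L)$ intervals of length $O(2^{-3L})$. Since $3L\le s$, the strip bound shows that the integrals of $\Theta_s$ and $\Theta_{s+1}$ over these intervals are
$$O(2^{L-3(\delta-1)L})=O(2^{-L/2}).$$
Sum over $L\ge\varepsilon s$.

In both cases, $\Theta_s(gv_\sigma)$ converges exponentially fast in $L^1[-1,2]$. It is $O(4^s)$-Lipschitz in $\sigma$, so taking $s=\lfloor n/3\rfloor$ gives the claim. ∎

**Lemma 6.2.** *Given a bounded set $B\subset G$, a constant $C$ and $0<\varepsilon<1/4$, there is $c>0$ such that*
$$\big|\{gw_0:g\in B,\ \operatorname{dist}(0,g^{-1}\Lambda)\le C2^{-s},\ \Theta_s(g)<2^{-\varepsilon s}\}\big|_{2^{-s}}\lesssim2^{(3-c)s}.$$

*Proof.* For such $g$, large $s$ and a small constant $\rho_0$, every $g'\in\mathsf B(g,\rho_0)$ satisfies:

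(i) $g'^{-1}\Lambda$ meets $[-\frac18,\frac18]\times[-2^{-s/2},2^{-s/2}]$;

(ii) $\nu_{g'}\big([-\frac14,\frac14]\times[-2^{-s-2},2^{-s-2}]\big)\lesssim2^{-(1+\varepsilon)s}$.

By (5.1) and Fubini's theorem, it suffices to show the following. For each bounded $g$, the set of $\sigma\in[0,1)$ for which $gv_\sigma$ satisfies (i) and (ii) has measure $O(2^{-cs})$.

To each dyadic interval $J$ of length $2^{-l}\le1/8$ we attach a function $f_J\ge0$ on $J$ with mean 1. Call $J$ *empty* if $g^{-1}\Lambda$ misses $[-\frac18,\frac18]\times(\text{middle half of }J)$.

- If $J$ is empty, let $f_J$ be the normalized indicator of its middle quarter.
- Otherwise choose a point $z\in g^{-1}\Lambda$ in that rectangle. Project $\psi(2^l\operatorname{Re}(\zeta-z))\,d\nu_g(\zeta)$ by $\operatorname{Im}$. The image gives $J$ mass $\asymp2^{-\delta l}$. Let $f_J$ be its normalized density on $J$.

Rescale $J$ to $[0,1)$. By (P2), (P3) and Lemma 6.1, we have $\|f_J-\mathbb E_nf_J\|_1\lesssim2^{-c_1n}$, uniformly in $J$.

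Let $\tau_J(\sigma)$ be the first $n\ge1$ with
$$\mathbb E_nf_J(\sigma)<\tfrac14\big(1+2^{-c_1n/2}\big).$$
The event $\tau_J=n$ forces $|\mathbb E_nf_J-\mathbb E_{n-1}f_J|\gtrsim2^{-c_1n/2}$, so it has probability $O(2^{-c_1n/2})$. The integral of $f_J$ over $\{\tau_J<\infty\}$ is at most $1/2$. The functions $f_J$ are uniformly integrable, so $P(\tau_J=\infty)\ge p$ for a uniform $p>0$. Hence, for a uniform $\lambda>0$,
$$\mathbb E\big[2^{\lambda\tau_J};\ \tau_J<\infty\big]\le1-p/2.$$

Run successive trials, starting with the dyadic interval of length $1/8$ containing $\sigma$. A trial on $J$ succeeds if $\tau_J(\sigma)=\infty$. Otherwise restart on the interval containing $\sigma$ that lies $\tau_J(\sigma)$ generations below $J$. Summing over the number of failures shows that some trial starts at a generation $l>\varepsilon s$ with probability only $O(2^{-\lambda\varepsilon s})$.

For all other $\sigma$, a trial succeeds at a generation $l\le\varepsilon s$. If its interval is empty, then $\sigma$ lies in the middle quarter, and (i) fails. If not, the mass in (ii) is $\gtrsim2^{-s-(\delta-1)l}$, and (ii) fails because $\delta-1<1$. ∎

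**Proposition 6.3.** *Let $t$ be a regular time of a tree. Put $i=\lfloor tm\rfloor$, $s=m-i$ and $y=gu_rb_i$.*

(a) *For $f\in\mathcal F$ there is $\varepsilon_0>0$ such that w.h.p. $|S_sf(yu_a)|\le2^{-\varepsilon_0m}$ for all $|a|\le1$.*

(b) *For every $\varepsilon>0$, w.h.p. at least $2^{(\delta-1)s-\varepsilon m}$ points $r'\in2^{-m}\mathbb Z$ satisfy $|r'-r|\le2^{1-i}$ and $\operatorname{dist}(r',g^{-1}\Lambda)\le2^{1-m}$.*

*Proof.* By Proposition 4.4(a) and monotonicity of $d_L$, there is $\eta>0$ with the following property. For each fixed $\eta'>0$, w.h.p.
$$d_L(yu_a)\ge2^{-3L}\qquad(\eta'm\le L\le\eta m,\ |a|\le1).$$
Proposition 5.2 now gives (a).

Apply Proposition 5.2 to $f_0$ at all levels between $km$ and $s$, and use (6.1). We obtain $\varepsilon_1\in(0,1/4)$, independent of $k$, such that for each fixed small $k$, w.h.p.
$$|\Theta_s(y)-\Theta_{\lfloor km\rfloor}(y)|\lesssim2^{-\varepsilon_1km}.$$

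Let $c$ be given by Lemma 6.2 for $\varepsilon_1/2$. Since $r$ is a leaf, $\operatorname{dist}(0,y^{-1}\Lambda)=O(2^{-s})$. For small $k$, Proposition 4.4(b) gives $T(t,k)>(3-c)k$. So w.h.p. $w(t)$ avoids the exceptional set of Lemma 6.2 at scale $\lfloor km\rfloor$. It follows that
$$\Theta_s(y)\gtrsim2^{-\varepsilon_1km/2}.$$

By (P3), $\Theta_s(y)$ is at most $O(2^{(1-\delta)s})$ times the number of points in (b). Take $k$ small. ∎

## 7. Proofs of the theorems

Let $\mu$ be a $U$-invariant ergodic Radon measure.

### The exceptional measures

If $g(\infty)\notin\Lambda$, the orbit $\Gamma gU$ is proper. An ergodic measure carried by proper orbits is carried by one of them. We may therefore assume that $g(\infty)\in\Lambda$ for almost every $x=\Gamma g$. Then $xb_{-m}$ lies in a fixed compact set for all large $m$.

Suppose that $\mu(YV)>0$ for some $Y=Y(w^*)$. For almost every $x$ there is exactly one $\sigma$ with $xv_\sigma\in Y$. Indeed, two such values would give distinct points of $\Gamma w^*$ at distance $O(2^{-m})$ in the frame $xb_{-m}$, contrary to Lemma 2.1(a).

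The value $\sigma$ is $U$-invariant, hence constant. So a $V$-translate of $\mu$ is carried by $Y$. If the stabilizer of $w^*$ is elementary, all $U$-orbits in $Y$ are closed. Otherwise [Bu, Ro] apply. In either case $\mu$ is of type 1 or 2.

From now on, assume that almost every $x$ lies in none of the sets $YV$. We must show that $\mu(f)=0$ for all $f\in\mathcal F$. Then $\mu$ is $N$-invariant, and it is a multiple of $m^{\rm BR}$ by [Ro, Wi].

Fix $f\in\mathcal F$. Enlarge $\Omega$ so that (5.4) applies and the points in Proposition 6.3(b) give returns to $\Omega$.

### Choosing the times

Fix $\varepsilon>0$ and a typical point $x=\Gamma g_0$. There are infinitely many $m$ with
$$d_{\varepsilon m}(xb_{-m})\ge2^{-2\varepsilon m}.\tag{7.1}$$
Otherwise Lemma 2.1(a) shows that the nearest special vector $w^*$ is eventually independent of $m$. Then $b_mg_0^{-1}w^*\to w_0$. By (2.1), $g_0^{-1}w^*\in Vw_0$, so $x\in Y(w^*)V$, which we have excluded.

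The function $\mathsf R_x$ is nondecreasing and $O(2^m)$. We will only use points for which it is eventually positive. Every interval $[m,m+m^{0.6}]$ with $m$ large then contains an integer $m'$ such that
$$\mathsf R_x(m'+2)\le2^{\sqrt{m'}}\,\mathsf R_x(m'-1).\tag{7.2}$$
Replace each time satisfying (7.1) by such an $m'$, and call the resulting sequence $m_j$. Let $g_j$ be bounded lifts of $xb_{-m_j}$. Then
$$|\mathcal L(g_j,m_j)|=\mathsf R_x(m_j),$$
and every tree in these sets has $\varphi(0)\le2\varepsilon$.

### Proof of Theorem B

The recurrence hypotheses imply that $\mu$ is conservative, so it is not of type 1. They also let us choose $\varepsilon$ and the sequence above so that
$$\lim\frac{\log\mathsf R_x(m_j)}{m_j}>\begin{cases}0&\text{under (I)},\\ \frac12+\varepsilon&\text{under (II)}.\end{cases}\tag{7.3}$$
Under (I), we use here that (7.1) holds for every $m$.

Write $m=m_j$ and $g=g_j$. For a node $(i,r)$ with frame $y$, let
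$$\mathcal N(y)=\#\{r'\in2^{-m}\mathbb Z:|r'-r|\le3\cdot2^{-i},\ \Gamma gu_{r'}b_m\in\Omega\}.$$
Declare the node good if
$$|\Sigma_{m-i}f(y)|\le2^{-m^{2/3}}\mathcal N(y).$$

We claim that eventually there are at most $2^{-m^{2/3}}\mathsf R_x(m)$ bad leaves. Otherwise the bad leaves contain a tree for which $A(1)$ is the limit in (7.3). By Proposition 4.5(b), this tree has a regular time $t$.

Apply Proposition 6.3, using $\varepsilon_0/2$ in part (b). It shows that w.h.p. every node of level $i=\lfloor tm\rfloor$ within $2^{-i}$ of the random leaf is good. This is impossible for a bad leaf, which proves the claim.

At each level, a return is counted by boundedly many nodes. So (5.4) and (7.2) give
$$\Big|\int\psi(2^{-m}r)f(xu_r)\,dr\Big|\lesssim m\,2^{-m^{2/3}}\mathsf R_x(m+2)=o\big(\mathsf R_x(m-1)\big).$$
Choose a nonnegative $F_0\in C_c(X)$ with $F_0\ge1$ on $\Omega u_{[-1,1]}$. The corresponding integral of $F_0$ is $\gtrsim\mathsf R_x(m-1)$.

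The function $\psi$ is an average of indicators of symmetric intervals. By Hopf's ratio ergodic theorem, the ratio of the two integrals therefore tends to $\mu(f)/\mu(F_0)$. Hence $\mu(f)=0$. ∎

### Proof of Theorem A

The preceding proof used the recurrence hypothesis only to obtain conservativity and (7.3). We verify both.

We use the thickness lemma of McMullen, Mohammadi and Oh ([MMO1]; see also [LO]). For Fuchsian ends there is $K_0>1$ with the following property. If $g(0),g(\infty)\in\Lambda$ and $\rho>0$, then $g(r)\in\Lambda$ for some real $r$ with $\rho/K_0\le|r|\le\rho$.

For a typical point $x=\Gamma g_0$, the line $\mathbb R$ meets $g_0^{-1}\Lambda$. Otherwise it lies in one component of the complement. That component is round and omits $\infty$, so it is a horizontal half-plane. Its boundary circle has a non-elementary stabilizer, and so belongs to $\mathcal S$ by Lemma 2.1(b) with $\rho=0$. This would give $x\in YV$.

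After moving $x$ along its orbit, we may thus assume that $g_0(0)\in\Lambda$. Thickness shows that the orbit returns to a compact set at unbounded times, so $\mu$ is conservative.

Choose $\varepsilon>0$ with $(\delta-1)(1-3\varepsilon)>\frac12+\varepsilon$, and take $(g_j,m_j)$ as above. Put $\lambda=1/(10K_0)$. Starting from $\{0\}$, at stage $n\ge1$ adjoin to each point a partner in $\mathbb R\cap g_j^{-1}\Lambda$ at distance between $\lambda^n/K_0$ and $\lambda^n$. Stop when $\lambda^n\asymp2^{-m_j}$, and round to $2^{-m_j}\mathbb Z$.

This gives $\asymp2^{\kappa m_j}$ leaves, where $\kappa=1/\log(1/\lambda)$. Those in an interval of length $2^{-am_j}$ can be covered by $O(2^{\kappa(b-a)m_j})$ intervals of length $2^{-bm_j}$. For the tree supplied by Lemma 4.1, $A$ is thus $\kappa$-Lipschitz with $A(1)=\kappa$. Hence $A(t)=\kappa t$.

By Lemma 4.2, $\varphi'=-1$ almost everywhere on $\{\varphi>0\}$. So $\varphi$ vanishes on $[2\varepsilon,1]$, and there is a regular time $t<3\varepsilon$. Proposition 6.3(b) gives, along a subsequence,
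$$\mathsf R_x(m_j+2)\ge2^{((\delta-1)(1-3\varepsilon)-o(1))m_j}.$$
With (7.2), this proves (7.3). ∎

### Proof of Theorem C

Write $C=g(\mathbb R\cup\{\infty\})$. If $gw_0\in\mathcal S$, then $C\cap\Lambda$ is the limit set of an elementary group, so it is finite.

Otherwise, for each $\varepsilon>0$, we have $d_{\varepsilon m}(g)\ge2^{-2\varepsilon m}$ infinitely often. If not, the nearest special vectors would eventually be constant, and hence equal to $gw_0$. Along these values of $m$, Lemma 4.1 and Proposition 4.5(a) give
$$|\mathcal L(g,m)|\le2^{(\delta-1+\varepsilon+o(1))m}.$$
By (P2), the set $g^{-1}\Lambda\cap[-1,1]$ has lower box dimension at most $\delta-1$. Two arcs of the form $g([-1,1])$ cover $C$. ∎

## References

[ARW] A. Algom, F. Rodriguez Hertz, Z. Wang, *Absolutely continuous convolutions and projections of fractal measures*, arXiv:2609.36035.

[BH] T. Bénard, W. He, *Multislicing and effective equidistribution for random walks on some homogeneous spaces*, preprint, 2024.

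[Bo] J. Bourgain, *The discretized sum-product and projection theorems*, J. Anal. Math. 112 (2010).

[Bu] M. Burger, *Horocycle flow on geometrically finite surfaces*, Duke Math. J. 61 (1990).

[CK] I. Choi, D. M. Kim, *Classification of horospherical invariant measures in higher rank: The Full Story*, arXiv:2601.22668.

[He] W. He, *Orthogonal projections of discretized sets*, J. Fractal Geom. 7 (2020).

[LLLO] O. Landesberg, M. Lee, E. Lindenstrauss, H. Oh, *Horospherical invariant measures and a rank dichotomy for Anosov groups*, J. Mod. Dyn. 19 (2023).

[LM] E. Lindenstrauss, A. Mohammadi, *Polynomial effective density in quotients of $\mathbb H^3$ and $\mathbb H^2\times\mathbb H^2$*, Invent. Math. 231 (2023).

[LMW] E. Lindenstrauss, A. Mohammadi, Z. Wang, *Effective equidistribution for some one parameter unipotent flows*, preprint, 2022.

[LO] M. Lee, H. Oh, *Orbit closures of unipotent flows for hyperbolic manifolds with Fuchsian ends*, Geom. Topol. 28 (2024).

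[Mi] N. Miller, *Arithmeticity, superrigidity, and totally geodesic submanifolds of infinite-volume hyperbolic manifolds*, arXiv:2610.23594.

[Mil] J. Millson, *On the first Betti number of a constant negatively curved manifold*, Ann. of Math. 104 (1976).

[MMO1] C. McMullen, A. Mohammadi, H. Oh, *Geodesic planes in hyperbolic 3-manifolds*, Invent. Math. 209 (2017).

[MMO2] C. McMullen, A. Mohammadi, H. Oh, *Horocycles in hyperbolic 3-manifolds*, Geom. Funct. Anal. 26 (2016).

[MO1] A. Mohammadi, H. Oh, *Ergodicity of unipotent flows and Kleinian groups*, J. Amer. Math. Soc. 28 (2015).

[MO2] A. Mohammadi, H. Oh, *Classification of joinings for Kleinian groups*, Duke Math. J. 165 (2016).

[MO3] A. Mohammadi, H. Oh, *Invariant Radon measures for unipotent flows and products of Kleinian groups*, arXiv:1510.03504.

[MR] C. Maclachlan, A. Reid, *The Arithmetic of Hyperbolic 3-Manifolds*, Springer, 2003.

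[MS] F. Maucourant, B. Schapira, *On topological and measurable dynamics of unipotent frame flows for hyperbolic manifolds*, arXiv:1702.01689.

[Ra] M. Ratner, *On Raghunathan's measure conjecture*, Ann. of Math. 134 (1991).

[Ro] T. Roblin, *Ergodicité et équidistribution en courbure négative*, Mém. Soc. Math. Fr. 95 (2003).

[Sh] P. Shmerkin, *On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions*, Ann. of Math. 189 (2019).

[SU] P. Shmerkin, S. Usuki, *Markov-driven self-similar measures and non-homogeneous slicing*, arXiv:2611.00962.

[Su1] D. Sullivan, *The density at infinity of a discrete group of hyperbolic motions*, Publ. Math. IHÉS 50 (1979).

[Su2] D. Sullivan, *Related aspects of positivity in Riemannian geometry*, J. Differential Geom. 25 (1987).

[Wi] D. Winter, *Mixing of frame flow for rank one locally symmetric spaces and measure classification*, Israel J. Math. 210 (2015).

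[Wu] M. Wu, *A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets*, Ann. of Math. 189 (2019).
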